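# A short proof of the quantitative fractal uncertainty principle in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Cohen's higher-dimensional fractal uncertainty principle, in the quantitative form due to Jin, Zhang and Zhang. It uses no Beurling–Malliavin theorem, no damping functions and no several complex variables. Beyond basic Fourier analysis, the only input is the Poisson–Jensen inequality in a half-plane. The proof also improves the exponent from triply to doubly exponentially small in the porosity parameter.

## 1. Introduction

Write $B(x,r)$ for an open ball, $\|\cdot\|$ for the norm of $L^2(\mathbb R^d)$, and $\hat f(\xi)=(2\pi)^{-d/2}\int e^{-ix\cdot\xi}f(x)\,dx$.

A set $X\subset\mathbb R^d$ is *$\nu$-porous on balls from scales $a$ to $b$* if every ball of diameter $R\in(a,b)$ contains a point $x$ with $B(x,\nu R)\cap X=\emptyset$. It is *$\nu$-porous on lines from scales $a$ to $b$* if every line segment of length $R\in(a,b)$ contains such a point.

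**Theorem 1.** *Let $d\ge1$, $0<\nu\le 1/3$ and $0<h<1$. Let $X\subset\mathbb R^d$ be measurable and $\nu$-porous on balls from scales $h$ to $1$. Let $Y\subset\mathbb R^d$ be $\nu$-porous on lines from scales $1$ to $h^{-1}$. Then every $f\in L^2(\mathbb R^d)$ with $\operatorname{supp}\hat f\subset Y$ satisfies*
$$
\|\mathbf 1_Xf\|\le 2h^{\beta}\|f\|,\qquad 
\beta=\exp\Big[-\exp\Big(\big(C_d\,\nu^{-2}|\log\nu|\big)^{2}\Big)\Big],
$$
*where $C_d\ge1$ depends only on $d$.*

### Previous results

Bourgain and Dyatlov [BD] proved a bound $Ch^\beta$, with some $\beta>0$, for $d=1$. The formulation with porous sets is from [DJ], and Jin and R. Zhang [JZ] made the exponent explicit. Han and Schlag [HS] treated product sets $Y$ in higher dimensions. Cohen [C1] treated all line-porous $Y$.

The best explicit exponent I know in that generality is the main theorem of L. Jin, A. Zhang and H. Zhang [JZZ, Theorem 1.1]. For $\nu<1/3$, $h<1/100$, $X\subset[-1,1]^d$ and $Y\subset[-h^{-1},h^{-1}]^d$, it gives the bound $C(\nu,d)\,h^{\beta'}\|f\|$ with
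$$
\beta'=\exp\Big[-\exp\Big(\big(C_d\,\nu^{-2}|\log\nu|\big)^{C_d\nu^{-1}|\log\nu|}\Big)\Big].
$$

All proofs known to me for line-porous sets have four parts:

1. A higher-dimensional Beurling–Malliavin theorem, proved by constructing plurisubharmonic functions and applying Hörmander's $\bar\partial$ theorem.
2. The construction from it of damping functions adapted to $Y$.
3. A unique continuation theorem for functions with rapidly decaying Fourier transform, proved by Cartan estimates [HS] or quasi-analyticity [JM].
4. An induction on scales with band-limited cutoffs.

The proof in [JZZ] quotes parts 1, 3 and 4 and tracks the constants. The most streamlined account I know is Cohen's thesis [C2]. It follows the same route, as does the recent extension to the Dunkl transform [ZD].

### What is new

Since $C_d\nu^{-1}|\log\nu|>2$, we have $\beta>\beta'$. So Theorem 1 contains [JZZ, Theorem 1.1]. It has one exponential fewer, an absolute prefactor, and no boundedness assumption on $X$ or $Y$.

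The main point is the proof, which uses none of the four parts above. Line porosity, used in one direction and at one scale, shows that if $f$ is small on a half-ball, then it is small near the centre of that half-ball (§§2–3). Hence smallness on the holes of $X$ would spread to all of $\mathbb R^d$, so the holes carry a definite share of the mass (§4). This gives a differential inequality for one weighted norm of $f$, and integrating it proves the theorem (§5).

Several ideas are borrowed. Bounding the mass in the holes from below is the strategy of [BD]. Lemma 2 adapts the harmonic-measure proof of the Logvinenko–Sereda theorem [HJ], with a splitting into half-lines as in proofs of Beurling's gap theorem [K]. Localizing in order to push smallness across a sphere is modelled on proofs of Holmgren's uniqueness theorem [H, Chapter VIII]. The last step is a continuous form of Widman's hole-filling argument [W].

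### The one quoted fact

For $R>0$ let $P_R(t)=\dfrac{R}{\pi(R^2+t^2)}$. This is a probability density on $\mathbb R$, and $P_R\ge 1/(8R)$ on $[-R,R]$. If $g\in L^2(\mathbb R)$ vanishes on $(-\infty,0)$, then
$$
\log\big|\widehat{e^{-Rx}g}\big|\le P_R*\log|\hat g|\qquad\text{on }\mathbb R. \tag{1}
$$
This is the Poisson–Jensen inequality [G, Chapter II, §4] for $\hat g$, which belongs to $H^2$ of the lower half-plane, evaluated at the points $\xi-iR$.

## 2. Crossing a hyperplane

**Lemma 2.** *Let $u\in L^2(\mathbb R^d)$, let $\theta$ be a unit vector, and let $R>0$. Suppose that every segment of length $2R$ parallel to $\theta$ contains an open interval of length $\nu R$ disjoint from $\operatorname{supp}\hat u$. Then for every $n\ge0$,*
$$
e^{\nu n/8}\int_{x\cdot\theta>0}e^{-2Rx\cdot\theta}|u|^2\;\le\; e^{n}\int_{x\cdot\theta\le0}|u|^2+\int_{x\cdot\theta>0}|u|^2. \tag{2}
$$

*Proof.* Rotate so that $x\cdot\theta=x_1$. Put
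$$
u_+=\mathbf 1_{\{x_1>0\}}u,\qquad u_-=u-u_+,\qquad v=e^{-Rx_1}u_+,\qquad E=\mathbb R^d\setminus\operatorname{supp}\hat u .
$$
Let $*$ denote convolution in $\xi_1$ only. By hypothesis, $P_R*\mathbf 1_E\ge\nu/8$. Apply (1) in the first variable, for almost every fixed $(\xi_2,\dots,\xi_d)$. This gives, almost everywhere,
$$
\frac{\nu n}{8}+\log|\hat v|^2\le P_R*\big(n\mathbf 1_E+\log|\hat u_+|^2\big).
$$
Exponentiate and use Jensen's inequality. Since $\hat u_+=-\hat u_-$ almost everywhere on $E$, we get
$$
e^{\nu n/8}|\hat v|^2\le P_R*\big(e^{n\mathbf 1_E}|\hat u_+|^2\big)\le P_R*\big(e^n|\hat u_-|^2+|\hat u_+|^2\big).
$$
Integrate over $\mathbb R^d$ and apply Plancherel's theorem. ∎

## 3. From a half-ball to a neighbourhood of its centre

Fix a real Schwartz function $\phi$ and a number $D\ge1$, depending only on $d$, such that:

- **(a)** $\hat\phi$ is supported in $\{|\xi|\le D\}$;
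- **(b)** $|\phi|\le1$ everywhere, and $\phi(x)^2\le e^{-1}$ for $|x|\ge1$;
- **(c)** $\phi(x)\ge e^{-D|x|}$ for $|x|\le 1/D$.

For instance, let $b$ be a smooth even probability density supported in the unit ball, and put $\phi(x)=\int\cos(Dx\cdot\xi)\,b(\xi)\,d\xi$. Then (a) is clear, (b) holds for large $D$, and (c) follows from $\cos t\ge e^{-t}$ on $[0,1]$. Set
$$
\kappa=2^{-10}\nu^2/D .
$$
From now on $X$, $Y$ and $f$ are as in Theorem 1. We may assume $X\ne\emptyset$ and $f\neq0$.

**Lemma 3.** *Let $s>0$ and let $n\ge1$ be an integer such that $R:=4Dn/(\nu s)$ lies in $(1,h^{-1})$. For $p\in\mathbb R^d$ and a unit vector $\theta$, let $H=\{x\in B(p,s):(x-p)\cdot\theta\le0\}$. Then*
$$
e^{\nu n/16}\int_{B(p,4\kappa s)\setminus H}|f|^2\;\le\;\int_{\mathbb R^d}\big(e^n\mathbf 1_H(x)+1\big)\,\phi\Big(\frac{x-p}{s}\Big)^2|f(x)|^2\,dx. \tag{3}
$$

*Proof.* Translating $f$ does not change $\operatorname{supp}\hat f$, so take $p=0$. Let $u(x)=\phi(x/s)^{n+1}f(x)$. By (a), every point of $\operatorname{supp}\hat u$ is within distance $(n+1)D/s\le\nu R/2$ of $Y$.

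By line porosity, the middle half of any segment of length $2R$ contains a point $\xi$ with $B(\xi,\nu R)\cap Y=\emptyset$. Then $B(\xi,\nu R/2)$ is disjoint from $\operatorname{supp}\hat u$, and it meets the segment in an interval of length $\nu R$. So (2) holds for $u$.

By (b), $|u|^2\le\phi(x/s)^2|f|^2$ everywhere, and $e^n|u|^2\le\phi(x/s)^2|f|^2$ for $|x|\ge s$. Hence the right side of (2) is at most the right side of (3).

If $x\in B(0,4\kappa s)\setminus H$, then $x\cdot\theta>0$. Since $4\kappa\le 1/D$, property (c) gives $|u(x)|\ge e^{-R|x|}|f(x)|$. For such $x$,
$$
e^{-2Rx\cdot\theta}|u|^2\ge e^{-4R|x|}|f|^2\ge e^{-16\kappa sR}|f|^2=e^{-\nu n/16}|f|^2 .
$$
Hence the left side of (2) is at least the left side of (3). ∎

## 4. The holes carry mass

In a window of size $s$, a sphere of radius $r$ stays within about $s^2/r$ of a hyperplane. Lemma 3 carries smallness a distance $4\kappa s$ across a hyperplane. With $s=\kappa r$, we can therefore pass from balls of radius $r$ to balls of radius $(1+\kappa^2)r$. We do this around all the holes of $X$ at once.

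Let $\rho(x)=\operatorname{dist}(x,X)$. For $\ell>0$ define
$$
w_\ell(x)=\frac{\ell}{\ell+\rho(x)},\qquad 
\Phi(\ell)=\int w_\ell|f|^2,\qquad 
d\mu_\ell=\frac{w_\ell|f|^2\,dx}{\Phi(\ell)} .
$$
Thus $\mu_\ell$ is a probability measure. Since $\rho$ is 1-Lipschitz,
$$
w_\ell(p)\le\big(1+|x-p|/\ell\big)\,w_\ell(x)\qquad\text{for all }x,p. \tag{4}
$$

Let $\omega_d$ be the volume of the unit ball, and put
$$
A=\frac1{\omega_d}\int(1+|y|)\phi(y)^2\,dy,\qquad K=1+4A\kappa^{-d},\qquad M=\Big\lceil\frac{16(1+\log K)}{\nu}\Big\rceil .
$$
Let $J$ be the least integer with $(1+\kappa^2)^J\ge2/\nu$, and let $N=M^J$. These constants depend only on $\nu$ and $d$. Since $e^{\kappa^2J}\ge2/\nu>e$, we have $N\ge J\ge\kappa^{-2}$.

**Proposition 4.** *If $N^2h<\ell<1$, then $\mu_\ell\{\rho>\nu\ell/2\}\ge e^{-N}$.*

*Proof.* Write $w=w_\ell$ and $\mu=\mu_\ell$. Let
$$
Z=\{\rho\ge\nu\ell\},\qquad Z_r=\{x:\operatorname{dist}(x,Z)<r\}.
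$$
By porosity of $X$, every ball of diameter $\ell$ meets $Z$. So $Z_r=\mathbb R^d$ for $r\ge\ell$. Also $\rho>\nu\ell/2$ on $Z_{\nu\ell/2}$, so it suffices to show that $\mu(Z_{\nu\ell/2})>e^{-N}$.

**Claim.** *If $\nu\ell/2\le r\le\ell$ and $n\in\{1,\dots,N\}$, then*
$$
\mu(Z_r)\le e^{-n}\quad\Longrightarrow\quad\mu\big(Z_{(1+\kappa^2)r}\big)\le Ke^{-\nu n/16}. \tag{5}
$$

To prove this, put $s=\kappa r$ and $\delta=\kappa s=\kappa^2r$. Lemma 3 applies with these $s$ and $n$, because
$$
2\pi<R=\frac{4Dn}{\nu\kappa r}\le\frac{8DN}{\nu^2\kappa\ell}\le\frac{N}{\kappa^2\ell}\le\frac{N^2}{\ell}<h^{-1}. \tag{6}
$$

Given $p\in Z_{r-\delta}$, choose $z\in Z$ with $|p-z|<r-\delta$, and a unit vector $\theta$ with $p-z=|p-z|\theta$. Every $x$ in the corresponding half-ball $H$ satisfies
$$
|x-z|^2\le|x-p|^2+|p-z|^2<r\delta+(r-\delta)^2\le r^2 .
$$
So $H\subset Z_r$, and (3) gives
$$
e^{\nu n/16}\int_{B(p,4\delta)\setminus Z_r}|f|^2\le\int\big(e^n\mathbf 1_{Z_r}(x)+1\big)\,\phi\Big(\frac{x-p}{s}\Big)^2|f(x)|^2\,dx. \tag{7}
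$$

Multiply (7) by $w(p)$, integrate over $p\in Z_{r-\delta}$, and exchange the order of integration. On the right, (4) and $s\le\ell$ give
$$
\int\phi\Big(\frac{x-p}{s}\Big)^2w(p)\,dp\le A\,\omega_ds^d\,w(x).
$$

On the left, keep only the points $x\in Z_{r+\delta}\setminus Z_r$. For such $x$, choose $z\in Z$ with $|x-z|<r+\delta$. The segment $[x,z]$ contains a point $q$ with $|q-x|\le3\delta$ and $|q-z|\le r-2\delta$. Then $B(q,\delta)\subset Z_{r-\delta}\cap B(x,4\delta)$. By (4) and $4\delta\le\ell$, we have $w\ge w(x)/2$ on this ball. Therefore
$$
\int_{Z_{r-\delta}\cap B(x,4\delta)}w(p)\,dp\ge\tfrac12\,\omega_d\delta^d\,w(x).
$$

Combining the two bounds and dividing by $\omega_ds^d\,\Phi(\ell)$ gives
$$
\tfrac12\kappa^de^{\nu n/16}\,\mu(Z_{r+\delta}\setminus Z_r)\le A\big(e^n\mu(Z_r)+1\big)\le2A .
$$
Hence $\mu(Z_{r+\delta})\le e^{-n}+4A\kappa^{-d}e^{-\nu n/16}\le Ke^{-\nu n/16}$, which proves the claim.

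Now let $r_j=(1+\kappa^2)^j\nu\ell/2$, so that $r_j<\ell$ for $j<J$ and $r_J\ge\ell$. Suppose that $\mu(Z_{r_0})\le e^{-N}$. The choice of $M$ ensures $Ke^{-\nu Mk/16}\le e^{-k}$ for all $k\ge1$. So (5) gives, by induction,
$$
\mu(Z_{r_j})\le\exp\big(-M^{J-j}\big)\qquad(0\le j\le J).
$$
For $j=J$ this reads $1=\mu(\mathbb R^d)\le e^{-1}$, a contradiction. ∎

## 5. Proof of Theorem 1

Put $\beta_0=e^{-2N}$. We have $\ell\,\partial_\ell w_\ell=w_\ell\,\rho/(\ell+\rho)\in[0,1]$, so we may differentiate $\Phi$ under the integral sign. Where $\rho>\nu\ell/2$ we have $\rho/(\ell+\rho)\ge\nu/3$. For $N^2h<\ell<1$, Proposition 4 therefore gives
$$
\frac{\ell\,\Phi'(\ell)}{\Phi(\ell)}=\int\frac{\rho}{\ell+\rho}\,d\mu_\ell\ge\frac\nu3\,e^{-N}\ge2\beta_0 .
$$
The last step uses $e^N\ge M\ge6/\nu$.

If $N^2h<1$, integrate this inequality against $d\ell/\ell$ from $N^2h$ to $1$. Since $w_\ell=1$ on $X$ and $w_\ell\le1$ everywhere,
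$$
\|\mathbf 1_Xf\|^2\le\Phi(N^2h)\le(N^2h)^{2\beta_0}\,\Phi(1)\le(N^2h)^{2\beta_0}\|f\|^2 .
$$
If $N^2h\ge1$, the inequality between the outer terms is trivial. Moreover $N^{2\beta_0}\le\exp(2Ne^{-2N})\le e^{1/e}<2$. So in all cases
$$
\|\mathbf 1_Xf\|\le2h^{\beta_0}\|f\| .
$$

It remains to bound $N$. With implied constants depending only on $d$,
$$
J\le1+2\kappa^{-2}\log(2/\nu)\lesssim\nu^{-4}|\log\nu|,\qquad \log M\lesssim|\log\nu| .
$$
Thus $\log(2N)=\log 2+J\log M\le(C_d\,\nu^{-2}|\log\nu|)^2$ for a suitable $C_d\ge1$. This says that $\beta_0\ge\beta$, and the theorem follows. ∎

## 6. Remarks

**Normalization.** If the Fourier transform is defined with the kernel $e^{-2\pi ix\cdot\xi}$, as in [C1], then $Y$ is replaced by $2\pi Y$ in our notation. By (6), the proof uses line porosity only at scales in $(2\pi,h^{-1})$. So Theorem 1 holds unchanged in that normalization.

**Dependence on the dimension.** This is left unspecified in [JZZ], and here it can be read off. The proof uses only (a)–(c) and $A<\infty$, so we may take
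$$
\phi(x)=\prod_{i=1}^d\Big(\frac{\sin3x_i}{3x_i}\Big)^2,\qquad D=6\sqrt d .
$$
Property (a) is clear, and (c) holds as before because $\hat\phi\ge0$ and $\phi(0)=1$. The inequality $(\sin t/t)^2\le(1+t^2/3)^{-1}$ gives (b), and also $\int(1+|y|)\phi^2\le2^d$. Hence $A\le d^{d/2}$. With absolute implied constants, it follows that $J\lesssim d\,\nu^{-4}|\log\nu|$ and $\log M\lesssim\log(d/\nu)$. So Theorem 1 holds with $C_d=C\sqrt{d\log(2d)}$ for an absolute constant $C$.

**Spectral gaps.** In [JZZ, §3], an explicit essential spectral gap for quasi-Fuchsian 3-manifolds is deduced from the quantitative uncertainty principle. That deduction uses only the statement of the principle, so Theorem 1 can be substituted in it. I do not reprove the deduction here.
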